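# Kähler–Einstein metrics on K-polystable Fano manifolds: a proof by classical methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Chen–Donaldson–Sun that a K-polystable Fano manifold admits a Kähler–Einstein metric. The proof uses neither Gromov–Hausdorff limits nor the minimal model program. The main new step is a direct proof of the partial $C^0$ estimate from volume comparison, the heat kernel and Bochner's formula.

## 1. Introduction

### 1.1. The theorem

Let $X$ be a Fano manifold of dimension $n$. We use the definitions of [CDS0]. A *test configuration* consists of an embedding $X\subset\mathbb P^N$ by a complete linear system $|-rK_X|$ and a one-parameter subgroup $\lambda$ of $GL(N+1,\mathbb C)$, such that the flat limit $W=\lim_{z\to0}\lambda(z)X$ is normal with log terminal singularities.

Let $d_m$ and $w_m$ be the dimension and total weight of $H^0(W,\mathcal O(m))$ for the action $s\mapsto s\circ\lambda(z)$, and write
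$$\frac{w_m}{m\,d_m}=F_0+\frac{F_1}{m}+O(m^{-2}).$$
The *Futaki invariant* is $F_1$. This is the usual sign: the degeneration of a smooth quadric surface to a quadric cone has $F_1>0$.

We call $X$ *K-polystable* ("K-stable" in [CDS0]) if $F_1\ge0$ for every test configuration, with $F_1>0$ whenever $W\not\cong X$.

**Theorem 1.** *A K-polystable Fano manifold admits a Kähler–Einstein metric.*

No assumption is made on $\operatorname{Aut}(X)$.

### 1.2. Previous proofs

The known proofs fall into two families.

*Metric limits.* The original proofs of Chen–Donaldson–Sun [CDS] and Tian [T2] use metrics with cone singularities. Datar–Székelyhidi [DaS], building on [Sz], use the smooth continuity path. Chen–Sun–Wang [CSW] use the Kähler–Ricci flow. All of these rest on Tian's partial $C^0$ estimate [T1], obtained by the method of Donaldson–Sun [DoS] from Cheeger–Colding theory or its analogue for the flow. Liu–Székelyhidi [LS] proved the estimate under a lower Ricci bound and noncollapsing, again using Cheeger–Colding theory. These proofs also need the automorphism group of a singular limit to be reductive, which they deduce from the uniqueness theorems of [Bn, BBEGZ].

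*Uniform stability.* Berman–Boucksom–Jonsson [BBJ] proved existence under the stronger hypothesis of uniform K-stability. K. Zhang [Zh] found a very short proof of this, and C. Li [Li] allowed automorphisms. To reach Theorem 1 one must add the results of Li–Xu [LX] and the finite generation theorem of Liu–Xu–Zhuang [LXZ]. These depend on the minimal model program and on boundedness theorems for Fano varieties. The recent existence theorem for general polarizations in [Tr] also assumes uniform stability.

### 1.3. What is new

We follow the strategy of [CDS, DaS], but replace each of its deep inputs by a short argument. The first input is the partial $C^0$ estimate.

**Theorem 2.** *Given $n$ and $\kappa>0$, there are $k_0\in\mathbb N$ and $b_0>0$ with the following property. Let $(X,\omega)$ be a compact Kähler $n$-fold with $\operatorname{Ric}\ge0$ whose unit balls have volume at least $\kappa$. Let $L$ be a Hermitian holomorphic line bundle with curvature form $\omega$. Then for each $x\in X$ there is $s\in H^0(X,L^{k_0})$ with $\sup|s|\le1$ and $|s(x)|\ge b_0$.*

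Such estimates are known [LS]. The new contributions are the following arguments.

1. Theorem 2 is proved on the given manifold, with no compactness argument (§2). As in [DoS], we correct an almost holomorphic Gaussian section. Here its modulus is the square root of the heat kernel. Its phase comes from volume comparison on the unit circle bundle and an approximate Poincaré lemma.
2. The limit variety is constructed, and shown to be normal, directly from the section rings (§3).
3. Reductivity is proved by Matsushima's eigenfunction argument [Ma], with Bochner's formula applied on the smooth approximating manifolds (§4). A trace identity from the same argument computes the Futaki invariant.
4. The twisting form is recorded by a single matrix. This removes the approximation of currents by divisors in [DaS].

The resulting proof is simpler in both length and prerequisites. It needs no Cheeger–Colding theory, cone metrics, Ricci flow, geodesics of Kähler metrics, uniqueness theorem for singular metrics, or birational geometry. Unlike [LXZ], it does not treat singular $X$.

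### 1.4. Conventions and quoted results

Put $d^c=\frac{\sqrt{-1}}2(\bar\partial-\partial)$, so that $dd^c=\sqrt{-1}\partial\bar\partial$. A Hermitian metric $e^{-\varphi}$ has curvature form $dd^c\varphi$. For a Kähler form $\omega$ with Riemannian metric $g$, write
$$\square=g^{j\bar k}\partial_j\partial_{\bar k}=\tfrac12\Delta,\qquad \operatorname{grad}u=g^{j\bar k}u_{\bar k}\,\partial_j .$$
We use Bochner formulas, Schauder estimates, the theorems of Myers and Bishop–Gromov, and the following classical results.

**(A) The continuity path** [Y, Au]. Let $\alpha\in2\pi c_1(X)$ be a Kähler form. Let $I$ be the set of $t\in[0,1]$ for which
$$\operatorname{Ric}\omega=t\omega+(1-t)\alpha\tag{1}$$
has a Kähler solution in $2\pi c_1(X)$. Then $0\in I$, and $I\cap[0,1)$ is open in $[0,1)$.

**(B) Heat kernel bounds** [LY]. Under the hypotheses of Theorem 2, for $0<t\le1$ and $C=C(n,\kappa)$,
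$$C^{-1}t^{-n}e^{-d(x,y)^2/3t}\le H(x,y,t)\le Ct^{-n}e^{-d(x,y)^2/5t}.$$

**(C) Hörmander's estimate** [De, Ch. VIII]. Suppose a Hermitian holomorphic line bundle on a compact Kähler manifold has curvature form $\Theta$ with $\Theta+\operatorname{Ric}\omega\ge c\,\omega$, where $c>0$. Then $\|\sigma-\Pi\sigma\|^2\le c^{-1}\|\bar\partial\sigma\|^2$ for every smooth section $\sigma$. Here $\Pi$ is the $L^2$ projection onto holomorphic sections.

**(D) The Evans–Krylov estimate.** Let $\varphi$ be a bounded plurisubharmonic function on a ball, with $C^{-1}\le(\varphi_{j\bar k})\le C$ as distributions. Suppose $\det\varphi_{j\bar k}$ agrees almost everywhere with a Lipschitz function. Then $\varphi$ is $C^{2,\gamma}$ in the interior for some $\gamma>0$, with bounds depending only on these data.

To obtain this form, note that by [Wa, §2] the equation can be written as a real concave uniformly elliptic equation. Since $\varphi\in W^{2,p}_{\rm loc}$ for all finite $p$, it is a viscosity solution [Lio], and [CC, Theorems 6.6 and 8.1] apply.

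**(E) Algebraic geometry.** We use the Hilbert scheme, Noether's theorem on finiteness of integral closure, and two further facts.

* *Hilbert–Mumford.* If $0$ lies in the closure of the orbit of $p$ in a representation of a reductive group, then $\lambda(z)p\to0$ as $z\to0$ for some one-parameter subgroup $\lambda$.
* *Riemann–Roch* [BHJ, Appendix]. For a line bundle $L$ on a normal projective variety $Y$ of dimension $d$,
$$\chi(Y,mL)=\frac{L^d}{d!}m^d-\frac{K_Y\cdot L^{d-1}}{2(d-1)!}m^{d-1}+O(m^{d-2}).$$

## 2. The partial $C^0$ estimate

In this section $(X,\omega,L)$ is as in Theorem 2, and positive constants $C,c$ depend only on $n$ and $\kappa$. By Bishop–Gromov, $\operatorname{vol}B(x,\rho)\ge\kappa\rho^{2n}$ for $\rho\le1$. So the hypotheses on $g$ also hold for $\Lambda g$ whenever $\Lambda\ge1$. In particular we may replace $(\omega,L)$ by $(k\omega,L^k)$.

The first lemma is standard.

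**Lemma 3.** *Every $s\in H^0(X,L)$ satisfies $\sup|s|+\sup|\nabla s|\le C\|s\|_{L^2}$.*

*Proof.* We have $\nabla^*\nabla s=ns$, so $\|\nabla s\|^2=n\|s\|^2$. The curvature of $L$ is parallel and $\operatorname{Ric}\ge0$. Hence Bochner's formula gives $\Delta w\ge-Cw$ for both $w=|s|^2$ and $w=|\nabla s|^2$. Thus $e^{Ct}\int H(y,\cdot,t)\,w$ is nondecreasing in $t$. Comparing $t\to0$ with $t=1$ and using (B) gives $w(y)\le C\int w$. ∎

The next lemma controls the holonomy of $L$.

**Lemma 4.** *There is $C_0=C_0(n,\kappa)\ge1$ such that, for each $x$, some power $L^q$ with $1\le q\le C_0$ has a smooth section $e$ on $B(x,1/C_0)$ with $|e|=1$ and $|\nabla e|\le C_0$.*

*Proof.* Let $\pi:P\to X$ be the unit circle bundle of $L^{-1}$. Give it the connection metric with fibres of length $2\pi$. Since $\omega$ is parallel, O'Neill's formulas show that the Ricci tensor of $P$ is $\operatorname{Ric}-\frac12g$ horizontally and $\frac n2$ vertically, with no mixed part. So $\operatorname{Ric}_P\ge-\frac12$.

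Fix $p$ above $x$, and let $\delta\le\pi$ be the maximum of $d_P(p,\cdot)$ on the fibre through $p$. Lifting paths horizontally shows that $\pi^{-1}B(x,\delta)\subset B_P(p,2\delta)$. Volume comparison in dimension $2n+1$ gives
$$c\,\delta^{2n}\le2\pi\operatorname{vol}B(x,\delta)\le\operatorname{vol}B_P(p,2\delta)\le C\delta^{2n+1}.$$
Hence $\delta\ge c$.

Smoothing $d_P(p,\cdot)$ gives a smooth real function $F$ on $P$ with $|\nabla F|\le2$ and oscillation at least $\delta/2$ on that fibre. Its Fourier components
$$F_q(p')=\frac1{2\pi}\int_0^{2\pi}F(e^{\sqrt{-1}\theta}p')\,e^{-\sqrt{-1}q\theta}\,d\theta$$
are sections of $L^q$ with $|\nabla F_q|\le2$. Parseval's identity gives $\sum q^2|F_q(p)|^2\le4$. So for every $Q$,
$$\delta/2\le4\sum_{q\ge1}|F_q(p)|\le4\sum_{q=1}^Q|F_q(p)|+8Q^{-1/2}.$$
Therefore $|F_q(p)|\ge c$ for some $1\le q\le C$. Take $e=F_q/|F_q|$ on a ball where $|F_q|\ge c/2$. ∎

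Next we find a scale at which the heat kernel is nearly Gaussian. We use Ni's entropy formula [Ni], in the way it is used to detect conical scales in [CJN].

**Lemma 5.** *Fix $x$ and put $f_t=-\log H(x,\cdot,t)$. For $\varepsilon,t_0\in(0,1]$ there is $t\in[e^{-C/\varepsilon^2}t_0,\,t_0]$ with*
$$Q(t):=\int|2t\operatorname{Hess}f_t-g|^2\,e^{-f_t}dV\le\varepsilon^2 .$$

*Proof.* Put $S=\int f_te^{-f_t}$ and $J=\int|\nabla f_t|^2e^{-f_t}=\int(\Delta f_t)e^{-f_t}$. The heat equation and Bochner's formula give
$$S'=J,\qquad J'=-2\int\big(|\operatorname{Hess}f_t|^2+\operatorname{Ric}(\nabla f_t,\nabla f_t)\big)e^{-f_t}.$$
In particular $J'\le-J^2/n$, so $0\le tJ\le n$. By (B) and volume comparison, $|S-n\log t|\le C$ for $t\le1$. Hence $\mathcal E=tJ+S-n\log t$ is bounded by $C$ on $(0,1]$. Expanding the square in $Q$ gives
$$\mathcal E'=tJ'+2J-n/t\le-Q(t)/2t .$$
Thus $\int_0^1Q(t)\,dt/t\le C$, and the lemma follows. ∎

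At such a scale, almost closed forms are almost exact.

**Lemma 6.** *Let $(X,g)$ be compact with $\operatorname{Ric}\ge0$. Let $\nu=e^{-f}dV$ be a smooth probability measure, and write $\|\cdot\|_p$ for the $L^p(\nu)$ norm. Suppose $\|\operatorname{Hess}f-g\|_2\le\varepsilon$. Then for every smooth real 1-form $\beta$ there is a smooth real function $u$ with*
$$\|\beta-du\|_2^3\le\|\beta\|_4^2\,\big(\sqrt2\,\|d\beta\|_2+\varepsilon\|\beta\|_2\big).$$

*Proof.* Choose $u$ so that $\gamma=\beta-du$ is $L^2(\nu)$-orthogonal to exact forms. Then $\|\gamma\|_2\le\|\beta\|_2$, and $\gamma$ is coclosed with respect to $\nu$. The weighted Bochner formula therefore gives, for every 1-form $\zeta$,
$$\int\langle d\beta,d\zeta\rangle\,d\nu=\int\big(\langle\nabla\gamma,\nabla\zeta\rangle+(\operatorname{Ric}+\operatorname{Hess}f)(\gamma,\zeta)\big)\,d\nu .$$
Take $\zeta=\gamma/w$, where $w=(|\gamma|^2+a^2)^{1/2}$ and $a>0$. Since $\langle\nabla\gamma,\gamma\rangle=w\nabla w$ and $|\gamma|\le w$,
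$$\langle\nabla\gamma,\nabla\zeta\rangle=\frac{|\nabla\gamma|^2-|\nabla w|^2}{w}\ge w|\nabla\zeta|^2\ge a|\nabla\zeta|^2 .$$
Since $|d\zeta|^2\le2|\nabla\zeta|^2$, we also have $\langle d\beta,d\zeta\rangle\le a|\nabla\zeta|^2+|d\beta|^2/2a$. Finally, $\operatorname{Ric}(\gamma,\zeta)\ge0$, $|\zeta|\le1$ and $\langle\gamma,\zeta\rangle\ge|\gamma|-a$. Together these give
$$\|\gamma\|_1\le a+\frac{\|d\beta\|_2^2}{2a}+\varepsilon\|\beta\|_2 .$$
Optimizing in $a$ yields $\|\gamma\|_1\le\sqrt2\|d\beta\|_2+\varepsilon\|\beta\|_2$. By orthogonality and Hölder's inequality,
$$\|\gamma\|_2^2=\int\langle\gamma,\beta\rangle\,d\nu\le\|\beta\|_4\,\|\gamma\|_1^{1/2}\|\gamma\|_2^{1/2}.$$
So $\|\gamma\|_2^3\le\|\beta\|_4^2\|\gamma\|_1$. ∎

**Proof of Theorem 2.** Fix $x$. Let $R\ge1$ be a number to be chosen in terms of $n$ and $\kappa$. The constants below do not depend on $R$.

*Step 1: the scale.* Put $\Lambda_0=(3C_0R)^2$. Apply Lemma 5 with $\varepsilon=R^{-6}$ and $t_0=1/(2\Lambda_0)$, and set $\Lambda=1/(2t)$. Then
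$$\Lambda_0\le\Lambda\le e^{CR^{12}}\Lambda_0 .$$
From now on we use the metric $\tilde g=\Lambda g$, with Kähler form $\tilde\omega$ and balls $B_\rho$ centred at $x$. Let $e^{-f}$ be its heat kernel based at $x$ at time $\frac12$. Put $\nu=e^{-f}d\tilde V$, and write $\|\cdot\|_p$ for the $L^p(\nu)$ norm. Lemma 5, (B) and volume comparison give
$$\|\operatorname{Hess}f-\tilde g\|_2\le R^{-6},\qquad \nu(X\setminus B_R)\le Ce^{-R^2/5}\le CR^{-24}.\tag{2}$$
They also give $e^{-f/2}\ge c_1$ on $B_1$, where $c_1=c_1(n,\kappa)>0$.

Taking the $(1,1)$ part of the Hessian in (2) gives $\|dd^cf-\tilde\omega\|_2\le CR^{-6}$. Moreover $\|\nabla f\|_4\le C$, because
$$\|\nabla f\|_4^4=\int\operatorname{div}(|\nabla f|^2\nabla f)\,d\nu\le C\|\nabla f\|_4^2\,\|\operatorname{Hess}f\|_2 .$$

*Step 2: a frame.* Let $j=\lfloor\Lambda/\Lambda_0\rfloor\ge1$, and apply Lemma 4 to $(j\omega,L^j)$. We obtain $q\le C_0$ and a unit section $e$ of $L^{jq}$ over $B_{3R}$ with $|\nabla e|\le1/(3R)$ in the metric $\tilde g$. Put
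$$l=\lceil\Lambda/(jq)\rceil\le CR^2,\qquad k=ljq,\qquad a=k/\Lambda\in[1,1+R^{-2}].$$
Then $e^{\otimes l}$ is a unit section of $L^k$ over $B_{3R}$. Write $\nabla e^{\otimes l}=-\sqrt{-1}\,\eta\otimes e^{\otimes l}$. The real 1-form $\eta$ satisfies $d\eta=a\tilde\omega$ and $|\eta|\le CR$.

*Step 3: the phase.* Let $\chi_1$ be a cutoff equal to $1$ on $B_{2R}$ and supported in $B_{3R}$, with $|\nabla\chi_1|\le2/R$. Put $\beta=\chi_1(\eta-a\,d^cf)$. Then $\|\beta\|_4\le CR$, and
$$d\beta=a\chi_1(\tilde\omega-dd^cf)+d\chi_1\wedge(\eta-a\,d^cf).$$
By (2) and Hölder's inequality, $\|d\beta\|_2\le CR^{-5}$. Lemma 6 gives a real function $u$ with $\|\beta-du\|_2\le C/R$.

*Step 4: the section.* Let $\chi_2$ be a cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$, with $|\nabla\chi_2|\le2/R$. Define
$$\sigma_0=\exp(-f/2+\sqrt{-1}\,u)\,e^{\otimes l},\qquad\sigma=\chi_2\sigma_0 .$$
We have $\bar\partial\sigma_0=-\sqrt{-1}\,(\eta-d^cf-du)^{0,1}\otimes\sigma_0$. Hence
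$$|\bar\partial\sigma|\le\big(|\nabla\chi_2|+|\beta-du|+(a-1)|\nabla f|\big)\,e^{-f/2}.$$
So in the unweighted norm of $L^2(d\tilde V)$ we have $\|\sigma\|\le1$ and $\|\bar\partial\sigma\|\le C/R$.

By (C), the holomorphic section $s=\Pi\sigma$ satisfies $\|s\|\le1$ and $\|s-\sigma\|\le C/R$. Since $kg=a\tilde g$ with $1\le a\le2$, Lemma 3 gives $|s|+|\nabla s|\le C$.

Suppose $|s(x)|\le c_1/2$. Since $|\sigma|\ge c_1$ on $B_1$, we get $|s-\sigma|\ge c_1/4$ on a ball $B_c$. This forces $\|s-\sigma\|\ge c'$ for some $c'=c'(n,\kappa)>0$. Now fix $R=R(n,\kappa)$ so large that this is impossible.

We have found $k\le2\Lambda\le K$, for an integer $K=K(n,\kappa)$, and a section $s\in H^0(X,L^k)$ with $\sup|s|\le C$ and $|s(x)|\ge c_1/2$. Take $k_0=K!$ and the section $(s/C)^{k_0/k}$. ∎

## 3. The limit of the continuity path

Let $X$ be Fano. Choose $r_0$ so that the section ring of $-r_0K_X$ is generated in degree one. Choose a basis $(s_j)$ of $H^0(X,-r_0K_X)$, and put $\alpha=r_0^{-1}dd^c\log\sum|s_j|^2$.

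If $r$ is a multiple of $r_0$, then $(\sum|s_j|^2)^{r/r_0}$ is a sum of squares of sections that span $H^0(X,-rK_X)$. Hence
$$\alpha=r^{-1}dd^c\log|S|^2\quad\text{for some basis $S$ of }H^0(X,-rK_X).\tag{3}$$

**Assume from now on that $X$ has no Kähler–Einstein metric.** Let $T=\sup I$. By (A), $0<T\le1$ and $T\notin I$. Choose solutions $\omega_i$ of (1) at times $t_i\to T$, with $t_i\ge T/2$. We pass to subsequences freely. Constants may now depend on these data, but not on $i$.

Let $V=\int\omega_i^n$, which is independent of $i$. All $L^2$ norms are taken with respect to the probability measure $\mu_i=\omega_i^n/V$.

Expand a function $w=\sum w_\lambda$ in eigenfunctions of $-\square$ for $\omega_i$. Since $\operatorname{Ric}\omega_i\ge t_i\omega_i$, Bochner's formula gives
$$\|\bar\partial\operatorname{grad}w\|^2\le\|\square w\|^2-t_i\|\bar\partial w\|^2=\sum_\lambda\lambda(\lambda-t_i)\|w_\lambda\|^2.\tag{4}$$
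In particular all nonzero eigenvalues are at least $t_i$, so the Poincaré inequality holds uniformly in $i$.

By Myers and Bishop–Gromov, Theorem 2 applies to $(X,\omega_i,-K_X)$ with a fixed $\kappa$. Let $r$ be a multiple of $r_0k_0$. Give $M=-rK_X$ a metric $h_i$ with curvature $r\omega_i$. Lemma 3, rescaled, gives for $s\in H^0(X,M^m)$ and $m\ge1$
$$\sup|s|^2\le Cm^n\|s\|^2,\qquad\sup|\nabla s|^2\le Cm^{n+1}\|s\|^2.\tag{5}$$
By Theorem 2 and (5), an orthonormal basis $Z^{(i)}=(Z_0^{(i)},\dots,Z_N^{(i)})$ of $H^0(X,M)$ satisfies
$$C^{-1}\le|Z^{(i)}|_{h_i}^2\le C.\tag{6}$$

### 3.1. The limit ring

Let $d_m=\dim H^0(X,M^m)$ and $A_m=\mathbb C^{d_m}$. For each $i$, identify $A_m$ with $H^0(X,M^m)$ by an orthonormal basis, using the constant $1$ when $m=0$. Write $a^{(i)}$ for the section corresponding to $a\in A_m$.

By (5), the multiplication maps $A_m\times A_l\to A_{m+l}$ are bounded independently of $i$. Along a diagonal subsequence they all converge. The limit makes $A=\bigoplus A_m$ a commutative graded ring, and
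$$(ab)^{(i)}-a^{(i)}b^{(i)}\to0\quad\text{uniformly on }X.$$

**Lemma 7.** *Let $b\in A$ be nonzero and homogeneous, and let $\delta>0$. There is a smooth function $\chi:[0,\infty)\to[0,1]$, vanishing near $0$, such that $\chi_i=\chi(|b^{(i)}|)$ satisfies*
$$\|\nabla\chi_i\|+\|1-\chi_i\|\le\delta\quad\text{for all }i.$$
*In particular, $\sup_i\mu_i\{|b^{(i)}|\le\epsilon\}\to0$ as $\epsilon\to0$.*

*Proof.* By (5) we may scale $b$ so that $|b^{(i)}|^2\le e^{-2}$. For small $\epsilon>0$, the function $y=-\log(|b^{(i)}|^2+\epsilon)$ satisfies $y\ge1$. It also satisfies $\Delta y\le C$, because $b^{(i)}$ is holomorphic. Hence
$$\int|\nabla\log y|^2d\mu_i=\int\frac{\Delta y}{y}\,d\mu_i\le C.$$
The set where $|b^{(i)}|^2\ge\|b\|^2/2$ has measure at least $\|b\|^2/2$, and $y\le C$ there. The Poincaré inequality now gives $\|\log y\|\le C$.

Letting $\epsilon\to0$, we see that $\psi_i=\log\log|b^{(i)}|^{-2}$ satisfies $\|\psi_i\|+\|\nabla\psi_i\|\le C$. Take $\chi_i=\zeta(\psi_i/D)$, where $\zeta=1$ on $(-\infty,1]$, $\zeta=0$ on $[2,\infty)$, and $D$ is large. Both norms in the statement are $O(1/D)$. ∎

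**Proposition 8.** *$A$ is a finitely generated normal domain.*

*Proof. Domain.* Let $a,b$ be nonzero and homogeneous. By Lemma 7, $|a^{(i)}b^{(i)}|$ has a uniform positive lower bound on a set of measure at least $\frac12$. So $ab\ne0$.

*Finite generation.* Let $A'$ be the subring generated by $A_1$. Then $W'=\operatorname{Proj}A'\subset\mathbb P^N$ has dimension at most $n$, since $\dim A'_m\le d_m$. Choose $y=(y_0,\dots,y_n)$ in $A_1$ with no common zero on $W'$.

By (6), every limit point of the varieties $Z^{(i)}(X)\subset\mathbb P^N$ lies in $W'$. Hence $|y^{(i)}|\ge c>0$ on $X$ for large $i$. So $y^{(i)}$ defines a finite map, of degree $e=c_1(M)^n$, from the cone $\operatorname{Spec}\bigoplus H^0(X,M^m)$ to $\mathbb C^{n+1}$.

Let $a\in A$, not necessarily homogeneous. By (5) and the bound $|y^{(i)}|\ge c$, the function $a^{(i)}$ is uniformly bounded on the preimage of the unit ball. The coefficients of its characteristic polynomial are therefore polynomials on $\mathbb C^{n+1}$ of bounded degree, uniformly bounded on the unit ball. Passing to a limit, $a$ satisfies a monic equation of degree $e$ over $\mathbb C[y]$.

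By the primitive element theorem, $\operatorname{Frac}A$ has degree at most $e$ over $\operatorname{Frac}\mathbb C[y]$. By finiteness of integral closure, $A$ is a finite $\mathbb C[y]$-module.

*Normality.* The integral closure of $A$ is nonnegatively graded. So let $a,b$ be homogeneous, with $a/b$ of degree $m\ge0$ and integral over $A$:
$$a^p+c_1a^{p-1}b+\dots+c_pb^p=0,\qquad c_j\in A_{jm}.$$
The same expression in $a^{(i)},b^{(i)},c_j^{(i)}$ tends uniformly to zero. Take $\chi_i$ from Lemma 7. On its support $|b^{(i)}|$ is bounded below, so $|a^{(i)}/b^{(i)}|\le C$ there for large $i$. The constant depends only on the bounds for the $c_j^{(i)}$, and not on $\delta$.

Thus $\sigma_i=\chi_ia^{(i)}/b^{(i)}$ is bounded and $\|\bar\partial\sigma_i\|\le C\delta$. By (C), $\|b^{(i)}\Pi\sigma_i-a^{(i)}\|\le C\delta$. In the limit, $a$ lies within $C\delta$ of the finite-dimensional space $bA_m$. Since $\delta$ is arbitrary, $a\in bA_m$. ∎

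Replace $r$ by a multiple, and $A$ by the corresponding Veronese subring, so that $A$ is generated by $A_1$. Estimates (5) and (6) still hold. Then
$$W=\operatorname{Proj}A\subset\mathbb P^N$$
is a normal variety contained in no hyperplane.

Let $X_i=Z^{(i)}(X)$. The surjections $\operatorname{Sym}^mA_1\to A_m$ defined by the $i$-th product converge to the surjection defined by the limit product. So their kernels converge, and $X_i\to W$ in the Hilbert scheme.

A flat morphism is smooth at the smooth points of its fibres. Hence, near each point of $W_{\rm reg}$, the $X_i$ are holomorphic graphs converging to $W$. We identify compact subsets of $W_{\rm reg}$ with subsets of $X_i$ by smooth embeddings converging to the inclusion.

Let $X_*=S(X)\subset\mathbb P^N$, with $S$ as in (3). Write $S$ as a constant multiple of $B_iZ^{(i)}$, where $B_i$ is an invertible matrix of operator norm $1$. Then $X_i=B_i^{-1}X_*$. We may assume $B_i\to B\neq0$. Put
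$$U=W_{\rm reg}\setminus\{BZ=0\},\qquad W^\circ=\begin{cases}U&\text{if }T<1,\\ W_{\rm reg}&\text{if }T=1.\end{cases}$$
Both are nonempty Zariski open subsets of $W$.

### 3.2. The limit metric

We regard sections of $\mathcal O(m)$ as homogeneous functions on affine cones in $\mathbb C^{N+1}$. On the cone over $X_i$, put
$$\Phi_i=\log|Z|^2-\log|Z^{(i)}|^2_{h_i},\qquad\Psi_i=\log|B_iZ|^2.$$
Then $h_i=e^{-\Phi_i}$, $dd^c\Phi_i=r\omega_i$ and $dd^c\Psi_i=r\alpha$. Put also $\Psi=\log|BZ|^2$.

Equation (1) says that
$$\mu_i=|\tau_i|^{2/r}\,e^{-(t_i\Phi_i+(1-t_i)\Psi_i)/r}\tag{7}$$
for a suitably scaled holomorphic trivialization $\tau_i$ of $K_{X_i}^r\otimes\mathcal O(1)$. Here, if $\tau=\tau'(dz_1\wedge\dots\wedge dz_n)^r$ locally, then $|\tau|^{2/r}$ means $|\tau'|^{2/r}$ times Lebesgue measure.

**Proposition 9.** *$W$ has log terminal singularities, and $K_W^r\otimes\mathcal O(1)$ has a trivialization $\tau$. Over $U$, the $\Phi_i$ converge locally smoothly to a function $\Phi$, with $\Phi-\log|Z|^2$ bounded. This function is smooth over $W^\circ$, and $\omega=r^{-1}dd^c\Phi$ is Kähler there. The measure $\mu=\omega^n/V$ has mass one, and*
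$$\mu=|\tau|^{2/r}\,e^{-(T\Phi+(1-T)\Psi)/r}.\tag{8}$$

Terms with a factor $1-T$ are always omitted when $T=1$.

*Proof.* Choose a nonzero homogeneous $b\in A$ vanishing on $W\setminus U$. For each $\epsilon>0$, the sets $\{|b^{(i)}|\ge\epsilon\}$ accumulate only on a compact subset of $U$. By Lemma 7, *no mass escapes*: for each $\delta>0$, some compact subset of $U$ has $\mu_i$-measure at least $1-\delta$ for all large $i$.

By (6), $\Phi_i-\log|Z|^2$ is uniformly bounded. Also $\Psi_i\le\log|Z|^2$. So (7) gives
$$\int_{X_i}|\tau_i|^{2/r}|Z|^{-2/r}\le C.$$
By the mean value inequality and Montel's theorem, $\tau_i\to\tau$ locally on $W_{\rm reg}$. Since no mass escapes, (7) shows that $\tau\not\equiv0$. By Hurwitz's theorem, $\tau$ vanishes nowhere on $W_{\rm reg}$.

As $W$ is normal, $rK_W$ is therefore Cartier, with local generators $\tau/Z_j$. By Fatou's lemma, $|\tau/Z_j|^{2/r}$ has finite integral near each point of $\{Z_j\neq0\}$. On a log resolution, this says that all discrepancies exceed $-1$. So $W$ is log terminal.

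Let $\omega_{FS}=dd^c\log|Z|^2$. By (5) and (6), $\omega_{FS}\le C\omega_i$ on $X_i$. On compact subsets of $U$, equation (7) bounds $\omega_i^n/\omega_{FS}^n$, so $\omega_i$ and $\omega_{FS}$ are uniformly equivalent there. The local potentials $\Phi_i/r$ are bounded and have bounded Laplacian, so they are locally bounded in $C^1$. Now (7), (D) and Schauder estimates give smooth convergence on $U$, and (8) follows there. The measure $\mu$ has mass one because no mass escapes.

Finally let $T=1$. Near any point of $W_{\rm reg}$, equation (8) and the bound $\omega_{FS}\le C\omega$ show that $\omega$ is uniformly equivalent to $\omega_{FS}$ off the analytic set $\{BZ=0\}$. Let $\varphi$ be the bounded local potential of $\omega$. The functions $\varphi-C^{-1}|z|^2$ and $C|z|^2-\varphi$ are bounded and plurisubharmonic off that set, so they extend plurisubharmonically across it. Thus $\varphi$ has bounded Laplacian and is $C^1$. By (8), (D) and Schauder estimates, it is smooth. ∎

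We record two consequences. First, with $h=e^{-m\Phi}$, the inner product on $A_m$ is
$$\langle s,s'\rangle=\int h(s,s')\,d\mu,$$
and (5) holds on $W^\circ$. This follows from smooth convergence, from (5) on $X_i$, and from the fact that no mass escapes.

Second, apply Lemma 7 to the element $b$ used in the proof. In the limit we obtain cutoffs
$$\chi\in C_c^\infty(U),\qquad0\le\chi\le1,\qquad\|\nabla\chi\|+\|1-\chi\|\ \text{arbitrarily small}.\tag{9}$$
Hence any smooth function $w$ on $W^\circ$ with $w,\nabla w\in L^2(\mu)$ is a $W^{1,2}$-limit of functions in $C_c^\infty(U)$. To see this, truncate its real and imaginary parts, multiply by $\chi$, and mollify. Likewise $\int\operatorname{div}Y\,d\mu=0$ for every smooth vector field $Y\in L^2$ with $\operatorname{div}Y\in L^1$.

## 4. Symmetries of the limit

The group $GL=GL(N+1,\mathbb C)$ acts on pairs consisting of a subscheme of $\mathbb P^N$ and a nonzero matrix up to scale, by
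$$g\cdot(Y,[D])=(gY,[Dg^{-1}]).$$
If $T<1$, put $p_0=(X_*,[\mathrm{Id}])$ and $p_\infty=(W,[B])$. If $T=1$, put $p_0=X_*$ and $p_\infty=W$. In both cases $B_i^{-1}\cdot p_0\to p_\infty$.

Let $G$ be the identity component of the stabilizer of $p_\infty$. We view a matrix $\xi$ as the holomorphic vector field $\sum(\xi Z)_j\,\partial/\partial Z_j$. The Lie algebra $\mathfrak g$ of $G$ consists of the $\xi$ that are tangent to the cone $\hat W$ over $W$ and, if $T<1$, satisfy $B\xi=\ell(\xi)B$ for some scalar $\ell(\xi)$.

Let $\xi$ be any matrix tangent to $\hat W$, and let $v$ be the induced vector field on $W^\circ$. The derivative $\theta=\theta_\xi=\xi\Phi$ is a function on $W^\circ$. From $dd^c\Phi=r\omega$ and the formula for the Chern connection,
$$v=r^{-1}\operatorname{grad}\theta,\qquad\xi s=\nabla_vs+m\theta s\quad(s\in A_m).\tag{10}$$
The Lie derivative of the trivialization $\tau$ along $\xi$ is $c(\xi)\tau$ for a constant $c(\xi)$. Differentiating (8) along $\xi$ gives
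$$\square\theta=r\operatorname{div}v=c(\xi)-T\theta-(1-T)\frac{\langle B\xi Z,BZ\rangle}{|BZ|^2}.\tag{11}$$

**Lemma 10.** *A matrix $\xi$ tangent to $\hat W$ lies in $\mathfrak g$ if and only if $\square\theta_\xi+T\theta_\xi$ is constant.*

*Proof.* By (11), only the "if" direction for $T<1$ needs proof. In that case $\langle B(\xi-\ell)Z,BZ\rangle=0$ on $\hat W$ for some constant $\ell$. The function $\langle B(\xi-\ell)Z,BZ'\rangle$ is holomorphic in $Z$, antiholomorphic in $Z'$, and zero on the diagonal. So it vanishes on $\hat W\times\hat W$. Since $\hat W$ spans $\mathbb C^{N+1}$, we get $B^*B(\xi-\ell)=0$. Hence $B\xi=\ell B$. ∎

Since $\theta_{\rm Id}=1$, it follows that
$$\mathfrak g=\mathbb C\,\mathrm{Id}\oplus\mathfrak g_0,\qquad\mathfrak g_0=\{\xi\in\mathfrak g:\square\theta_\xi=-T\theta_\xi\}.$$
By (11), an element $\xi\in\mathfrak g$ lies in $\mathfrak g_0$ exactly when $c(\xi)=(1-T)\ell(\xi)$.

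**Lemma 11.** *If $\xi\in\mathfrak g_0$, then $\theta=\theta_\xi$ and $\nabla\theta$ lie in $L^2(\mu)$.*

*Proof.* The flow $e^{z\xi}$ preserves $W^\circ$. The functions $w_z=\Phi\circ e^{z\xi}-\Phi$ on $W^\circ$ are uniformly bounded for $|z|\le2$. By (8) and the identity $c(\xi)=(1-T)\ell(\xi)$,
$$(\omega+r^{-1}dd^cw_z)^n=(e^{z\xi})^*\omega^n=e^{-Tw_z/r}\omega^n.\tag{12}$$
So for $|z|\le2$ the flow changes $\mu$ by a uniformly bounded factor.

Let $Z$ be a unit vector over $W^\circ$. The function $z\mapsto\Phi(e^{z\xi}Z)$ is subharmonic on $|z|\le2$, and bounded independently of $Z$. A nonnegative subharmonic function $p$ satisfies $\Delta p^2\ge2|\nabla p|^2$. Adding a constant and integrating against a fixed cutoff, we get
$$\int_{|z|\le1}|\theta(e^{z\xi}Z)|^2\,d\mathrm{Area}(z)\le C.$$
Integrating with respect to $\mu$ and using (12) shows that $\theta\in L^2$. For real $s$ we have $\partial_sw_s=2\operatorname{Re}\theta\circ e^{s\xi}$. Hence $\|w_s\|\le Cs$ for $0<s\le1$.

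Apply the inequality $\log\det\le\operatorname{tr}-n$ to (12). It gives $\square w_s\ge-Tw_s$. Multiply by $\chi^2w_s^+$, with $\chi$ as in (9), and integrate by parts:
$$\int\chi^2|\nabla w_s^+|^2d\mu\le4\|w_s\|^2+4\sup|w_s|^2\,\|\nabla\chi\|^2 .$$
Letting $\chi\to1$ gives $\|\nabla w_s^+\|\le Cs$.

As $s\downarrow0$, the quotient $w_s/s$ converges locally smoothly to $2\operatorname{Re}\theta$. By Fatou's lemma, $\nabla(\operatorname{Re}\theta)^+\in L^2$. Apply this to $\pm\xi$ and $\pm\sqrt{-1}\,\xi$. ∎

For $\xi\in\mathfrak g_0$ we may now integrate by parts, using (9). This gives
$$\int\theta\,d\mu=0,\qquad\|\nabla\theta\|^2=2T\|\theta\|^2.\tag{13}$$
For $s,s'\in A_m$, the vector field $h(s,s')\,v$ has divergence $h(\nabla_vs,s')-\frac Tr\theta\,h(s,s')$. By (5) and Lemma 11, this integrates to zero. With (10) we obtain
$$\langle\xi s,s'\rangle=\Big(m+\frac Tr\Big)\int\theta_\xi\,h(s,s')\,d\mu.\tag{14}$$

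**Proposition 12.** *$G$ is reductive.*

*Proof.* Let $\xi\in\mathfrak g_0$ and $\theta=\theta_\xi$. We construct $\xi'\in\mathfrak g_0$ with $\theta_{\xi'}=\bar\theta$.

Approximate $\bar\theta$ in $W^{1,2}$ by functions in $C_c^\infty(U)$. Transplant these to $X_i$ and subtract their means. By (13), a diagonal sequence gives functions $\vartheta_i$ on $X_i$ of mean zero, bounded in $W^{1,2}$, such that $\vartheta_i\to\bar\theta$ in $L^2_{\rm loc}(U)$ and
$$\sum_\lambda(\lambda-t_i)\|(\vartheta_i)_\lambda\|^2=\tfrac12\|\nabla\vartheta_i\|^2-t_i\|\vartheta_i\|^2\longrightarrow0 .$$
Every term of this sum is nonnegative. So the part of $\vartheta_i$ with $\lambda>2$ tends to zero in $L^2$, and we discard it. Then (4) shows that $v_i=r^{-1}\operatorname{grad}\vartheta_i$ satisfies $\|\bar\partial v_i\|\to0$.

Consider the following smooth sections of $\mathcal O(1)$ on $X_i$, which are bounded in $L^2$:
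$$\sigma_{ij}=\nabla_{v_i}Z_j+\vartheta_iZ_j .$$
In $\bar\partial\sigma_{ij}$, the curvature term cancels $Z_j\bar\partial\vartheta_i$. What remains is the contraction of $\bar\partial v_i$ with $\nabla Z_j$. By (5), $\|\bar\partial\sigma_{ij}\|\to0$. By (C), $\sigma_{ij}$ differs from a linear form by a section tending to zero in $L^2$.

Take weak limits on $U$. We obtain a matrix $\xi'$ with
$$(\xi'Z)_j=\nabla_{v'}Z_j+\bar\theta Z_j,\qquad v'=r^{-1}\operatorname{grad}\bar\theta .$$
So over $U$, the vector field $\xi'$ is the horizontal lift of $v'$ plus $\bar\theta$ times the Euler field. It is therefore tangent to $\hat W$. Horizontal vectors annihilate $\Phi$, so $\theta_{\xi'}=\bar\theta$. Since $\square$ is a real operator, Lemma 10 gives $\xi'\in\mathfrak g_0$.

By (14) with $m=1$, the matrix $\xi'$ is the adjoint of $\xi$. Thus $\mathfrak g$, and hence $G$, is closed under adjoints. The faithful representation $\mathbb C^{N+1}$ of $G$ is then completely reducible, so $G$ is reductive. ∎

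**Proposition 13.** *If $\xi\in\mathfrak g_0$, then $\operatorname{tr}(\xi|A_m)=o(m\,d_m)$.*

*Proof.* Let $\rho_m=d_m^{-1}\sum|s_j|_h^2$, where $(s_j)$ is an orthonormal basis of $A_m$. By (14),
$$\operatorname{tr}(\xi|A_m)=(m+T/r)\,d_m\int\theta\rho_m\,d\mu .$$
By (13), it suffices to show that $\rho_m\to1$ in $L^2(\mu)$. We have $\int\rho_m\,d\mu=1$, and $\rho_m\le C$ by (5).

We use the standard local upper bound for Bergman functions (compare [Be]). At $p\in U$, choose coordinates and a frame in which the metric on $\mathcal O(1)$ has weight $r|z|^2+o(|z|^2)$. Apply the mean value inequality on $|z|\le D/\sqrt m$. Let $m\to\infty$ and then $D\to\infty$. Uniformly in $s\in A_m$, this gives
$$\|s\|^2\ge(1-o(1))\,\frac{n!}{V}\Big(\frac{2\pi}{mr}\Big)^n|s(p)|_h^2 .$$
By Riemann–Roch on $X$, $d_m\sim(mr/2\pi)^nV/n!$. Hence $\limsup\rho_m(p)\le1$.

By dominated convergence, $\int|\rho_m-1|\,d\mu=2\int(\rho_m-1)^+d\mu\to0$. Since $\rho_m$ is uniformly bounded, the convergence also holds in $L^2$. ∎

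## 5. Proof of Theorem 1

### 5.1. A test configuration

The following slice argument is known; see [Do] and [CDS]. We include the proof.

**Lemma 14.** *There are $g\in GL$ and a one-parameter subgroup $\lambda$ of $G$, possibly trivial, with $\lim_{z\to0}\lambda(z)g\cdot p_0=p_\infty$.*

*Proof.* By the Plücker and Segre embeddings, we may regard $p_0$ and $p_\infty$ as points of $\mathbb P(E)$ for a representation $E$ of $GL$. Let $O$ be the orbit of $p_0$, and let $d$ be the dimension of the stabilizer of $p_0$.

Write $p_\infty=[\hat p]$. Since $G$ is reductive, the subspace $\mathbb C\hat p+\mathfrak{gl}\cdot\hat p$ has a $G$-invariant complement $E'$. The slice
$$\Sigma=\{[\hat p+e]:e\in E'\}$$
is a linear representation of $G$ with origin $p_\infty$. Its codimension in $\mathbb P(E)$ is $\dim GL-\dim G$.

Let $\Sigma'\subset\Sigma$ be the set where $\Sigma$ is transverse to the $GL$-orbits. It is $G$-invariant and Zariski open, and it contains $p_\infty$. The map $GL\times\Sigma'\to\mathbb P(E)$ is a submersion, hence open. Since $p_\infty\in\overline O$, it follows that $p_\infty$ lies in the closure of $O\cap\Sigma'$.

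By transversality, $O\cap\Sigma'$ is smooth of pure dimension $\dim G-d$. Each $G$-orbit in it has at least this dimension, and so is open. There are therefore finitely many such orbits, and one of them has $p_\infty$ in its closure. Apply the Hilbert–Mumford theorem in $\Sigma$. ∎

Write $\lambda(z)=z^\xi$, with $\xi\in\mathfrak g$. The varieties $\lambda(z)gX_*$ converge to $W$ in the Hilbert scheme. By Propositions 8 and 9, this is a test configuration for $X$ in the sense of §1.1. For large $m$ we have $w_m=\operatorname{tr}(\xi|A_m)$.

### 5.2. Its Futaki invariant

**Lemma 15.** *We have $F_1=\dfrac{1-T}{2r}\,\big(F_0-\ell(\xi)\big)$. In particular $F_1=0$ if $T=1$.*

*Proof.* Let $A_{m,a}$ be the $a$-eigenspace of $\xi$ on $A_m$. Consider
$$\mathcal W=\operatorname{Proj}_{\mathbb P^1}\bigoplus_{m,a}A_{m,a}\otimes\mathcal O_{\mathbb P^1}(a).$$
This is a locally trivial bundle over $\mathbb P^1$ with fibre $W$, so it is normal. Its tautological line bundle $\mathcal L$ satisfies $\chi(\mathcal W,m\mathcal L)=w_m+d_m$ for large $m$. Since $\tau$ has weight $c=c(\xi)$, the divisor $rK_{\mathcal W/\mathbb P^1}+\mathcal L$ is linearly equivalent to $c$ times a fibre.

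Let $e$ be the degree of $W$. Riemann–Roch on $W$ and on $\mathcal W$ gives $\mathcal L^{n+1}=(n+1)eF_0$, and
$$d_m=\frac{em^n}{n!}\Big(1+\frac n{2rm}+O(m^{-2})\Big),$$
$$w_m=\frac{em^{n+1}}{n!}\Big(F_0+\frac{(n+1)F_0-c}{2rm}+O(m^{-2})\Big).$$
Hence $F_1=(F_0-c)/2r$.

Write $\xi=a\,\mathrm{Id}+\xi_0$ with $\xi_0\in\mathfrak g_0$. By Proposition 13, $a=F_0$. So $\square\theta_\xi+T\theta_\xi=TF_0$, and (11) gives $c=TF_0+(1-T)\ell(\xi)$. Substituting proves the lemma. ∎

### 5.3. Conclusion

Suppose that $X$ is K-polystable. We reach a contradiction in each of three cases.

**Case 1: $T=1$.** By Lemma 15, $F_1=0$. K-polystability gives $W\cong X$. So $W$ is smooth and $W^\circ=W$. By (8), $\omega$ is a smooth Kähler–Einstein metric on $W\cong X$, contrary to our assumption.

**Case 2: $T<1$ and $\xi$ is a scalar matrix.** Then $\lambda$ acts trivially, so $(W,[B])=(gX_*,[g^{-1}])$. Thus $B$ is invertible, $W^\circ=W$, and $B$ maps $W$ isomorphically onto $X_*$. This map identifies $r^{-1}dd^c\Psi$ with $\alpha$. By (8), $\omega$ solves (1) at $t=T$. This contradicts $T\notin I$.

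**Case 3: $T<1$ and $\xi$ is not a scalar matrix.** Let $a_+$ be the largest eigenvalue of $\xi$, and let $P_+$ be the corresponding spectral projection. By Lemma 14,
$$[B]=\lim_{z\to0}[g^{-1}z^{-\xi}]=[g^{-1}P_+].$$
Hence $\ell(\xi)=a_+$.

Choose an eigenvector $s\in A_1$ with eigenvalue $a<a_+$. Since $A$ is generated by $A_1$, all weights on $A_{2m}$ are at most $2ma_+$. On the subspace $s^mA_m$ they are at most $m(a+a_+)$. This subspace has dimension $d_m$, because $A$ is a domain. Since $d_m/d_{2m}\to2^{-n}$,
$$F_0\le a_+-2^{-n-1}(a_+-a)<\ell(\xi).$$
Lemma 15 gives $F_1<0$, contradicting K-polystability.

Therefore $X$ admits a Kähler–Einstein metric. ∎
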